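\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\C}{\mathbb C}\newcommand{\R}{\mathbb R}\newcommand{\Z}{\mathbb Z}
\newcommand{\cF}{\mathcal F}\newcommand{\cQ}{\mathcal Q}\newcommand{\cD}{\mathcal D}
\newcommand{\tp}{\mathbf}
\newcommand{\RM}{\operatorname{RM}}\newcommand{\PSU}{\mathrm{PSU}}
\newcommand{\End}{\operatorname{End}}\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\id}{\mathrm{id}}

\begin{document}
\title{Real multiplication and quantum symmetries of noncommutative tori}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\lambda=(q+q^{-1})^2\ge508$. We show that the tensor category $\PSU(2)_q$ has a strongly outer action on a simple noncommutative torus if and only if multiplication by $\lambda$ preserves the range of the trace on $K_0$. This determines all large Jones indices of tracial extensions of every simple noncommutative torus. The values that occur for some torus are exactly the real algebraic integers in this range. A corresponding statement holds for all classifiable C*-algebras of real rank zero with unique trace.
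\end{abstract}
\maketitle

\section{Introduction}

A unitary tensor category $\mathcal C$ acts on a unital C*-algebra $A$ through a C*-tensor functor $F:\mathcal C\to\mathrm{Bim}(A)$, where the target consists of the correspondences that are finitely generated projective as right modules. Suppose that $A$ is simple and infinite dimensional, with a unique trace $\tau$. Then each $F(X)$ extends to a bimodule over the $\mathrm{II}_1$ factor $N=\pi_\tau(A)''$. We call the action \emph{strongly outer} if the resulting functor to $\mathrm{Bim}(N)$ is fully faithful. Similarly, a \emph{tracial extension of index $\lambda$} is a unital inclusion $A\subseteq B$ with a conditional expectation $E$ of Watatani index $\lambda1$ \cite{Wat} such that $\tau\circ E$ is a trace.

Evans and Jones \cite{EJ} asked which non-invertible symmetries noncommutative tori possess. They built actions of particular fusion categories, each on a torus chosen to fit it. They also proved that infinitely many of the categories $\PSU(2)_k$ act on no torus at all. Kitamura \cite{Kit} has since shown that several representation categories of compact quantum groups, all with integer dimensions, act outerly on every classifiable C*-algebra.

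For the hyperfinite $\mathrm{II}_1$ factor, Wan and Wu \cite{WW} proved that every $\lambda\ge16$ is the index of an irreducible subfactor, and Bisch and Nicoara \cite{BN} obtained principal graph $A_\infty$ for every $\lambda\ge20$. These results concern the weak closure. They do not say which symmetries are carried by a prescribed C*-algebra.

We answer this question, at large index, for the categories $\PSU(2)_q=\mathrm{Rep}\,\mathrm{SO}_q(3)$ with $0<q<1$. This is the even part of the Temperley--Lieb--Jones standard invariant of index $\lambda=(q+q^{-1})^2$. Define the ring of \emph{real multiplications} of $A$ by
$$\RM(A):=\{\lambda\in\R\ :\ \tau_*\circ\kappa=\lambda\tau_*\text{ for some }\kappa\in\End(K_0(A))\}.$$

\begin{thm}\label{main}
Let $A$ be a simple noncommutative torus. More generally, let $A$ be a simple, separable, unital, nuclear, infinite dimensional C*-algebra with tracial rank zero and unique trace that satisfies the UCT. For $\lambda=(q+q^{-1})^2\ge508$, the following are equivalent.
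\begin{enumerate}
\item $\lambda\in\RM(A)$.
\item $A$ has a tracial extension of index $\lambda$.
\item $A$ has a tracial extension of index $\lambda$ whose weak closure is an irreducible subfactor with Temperley--Lieb--Jones standard invariant.
\item $\PSU(2)_q$ has a strongly outer action on $A$.
\end{enumerate}
\end{thm}

Thus the elementary K-theoretic obstruction is the only one. For $\lambda\ge508$ we deduce the following in Section \ref{sec:cons}.
\begin{enumerate}
\item If $\theta$ is not quadratic, the indices of tracial extensions of the irrational rotation algebra $A_\theta$ are the integers. If $\theta$ is quadratic, they are the elements of the multiplier order of $\Z+\theta\Z$, and these are dense in the half-line.
\item $\PSU(2)_q$ acts strongly outerly on some simple noncommutative torus if and only if $\lambda$ is an algebraic integer. There is no condition on the degree of $\lambda$, in contrast with the no-go theorem of \cite{EJ}.
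\item There is no condition on the Galois conjugates of $\lambda$ either. If one of them has modulus greater than $\lambda$, the action cannot be an AT-action, so it is out of reach of the method of \cite{EJ}.
\end{enumerate}

The last point shows that in general we cannot build the action from actions on circle algebras. Instead we write $\lambda$, approximately, as a sum of a bounded number of projections of $A$, and we move these projections towards the center of $A$ one step at a time. Each step is a matrix of projections with prescribed row and column sums. Section \ref{sec:chains} shows that such a chain converges in norm to a tracial extension, and Section \ref{sec:mix} computes its standard invariant. The steps are supplied by a statement about matrices, Proposition \ref{transport}. Its hypothesis involves a single equality of ranks and no divisibility condition. This is what allows us to work in an algebra with prescribed, finitely generated $K_0$.

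Several ingredients have antecedents. Scalar sums of projections were studied in \cite{KRS}. Arrays of projections with prescribed row and column sums are central to \cite{WW}, and the four-dimensional gadget in Lemma \ref{triples} is closely related to \cite[Lemma 4.2]{WW}. The use of inner faithful representations of quantum permutation groups to force outerness appears in \cite{Kit}.

We have not optimized the constant $508$, and we prove no existence result below it. Lowering it to $4$ would realize every number above $4$ as the index of an irreducible hyperfinite subfactor. That problem remains open, and the opposite is conjectured in \cite{Pop}.

\section{Actions of tensor categories from chains of projections}

In Sections \ref{sec:chains} and \ref{sec:mix}, $A$ is a simple, separable, unital, infinite dimensional C*-algebra with unique trace $\tau$, and $N=\pi_\tau(A)''$.

\subsection{Chains and extensions}\label{sec:chains}

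\begin{defn}
Let $\Sigma$ be a finite set and $\lambda>4$. A \emph{$\lambda$-chain} in $A$ consists of projections $v^j_a,\ p^j_{ab}\in A$, for $j\ge1$ and $a,b\in\Sigma$, and increasing finite self-adjoint sets $\cF_j\subseteq A$ with dense union. We require the following elements to have norm less than $4^{-j}$:
\begin{enumerate}
\item[(C1)] $\sum_av^j_a-\lambda1$, \quad $\sum_bp^j_{ab}-v^j_a$, \quad $\sum_ap^j_{ab}-v^{j+1}_b$;
\item[(C2)] $[p^j_{ab},p^{j+1}_{bc}]$ for all $a,b,c$;
\item[(C3)] $[x,v^j_a]$ and $[x,p^j_{ab}]$ for $x\in\cF_j$.
\end{enumerate}
We also require the finite sets to grow quickly:
\begin{enumerate}
\item[(C4)] $\cF_{j+1}$ contains every sum of at most $|\Sigma|^{j^2}$ products of at most $j^2$ elements of $\cF_j\cup\{v^j_a\}\cup\{p^{j-1}_{ab}\}$. Moreover, for each $x\in\cF_j$, some convex combination of conjugates of $x$ by unitaries in $\cF_{j+1}$ is within $4^{-j}$ of $\tau(x)1$ in $\|\cdot\|_2$.
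\end{enumerate}
\end{defn}

Note that (C2) only concerns entries that share the middle index $b$.

\begin{prop}\label{extension}
A $\lambda$-chain determines a unital inclusion $A\subseteq B$ and a conditional expectation $E:B\to A$ of finite Watatani index such that $\tau\circ E$ is a trace.
\end{prop}

\begin{proof}
Set $P_j=\mathrm{diag}(v^j_a)$ and $p^j=(p^j_{ab})$ in $M_\Sigma(A)$. If a sum of projections $e_i$ is within $\epsilon$ of a projection $v$, then $\|(1-v)e_i\|^2\le\epsilon$, and $\|e_ie_k\|^2\le\epsilon$ for $i\ne k$. Hence (C1) gives
$$p^jp^{j*}=P_j+O(2^{-j}),\qquad p^{j*}p^j=P_{j+1}+O(2^{-j}).$$
For all $j$ from some $j_0\ge2$ on, there is therefore a partial isometry $S_j=p^j+O(2^{-j})$ with $S_jS_j^*=P_j$ and $S_j^*S_j=P_{j+1}$.

Let $Y=P_{j_0}A^\Sigma$ and $W_j=S_{j_0}\cdots S_{j-1}$, and let $y^j_a\in Y$ be the columns of $W_j$. For each $j$ they form a frame of $Y$, and
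\begin{equation}\label{frames}
\langle y^j_a,y^j_b\rangle=\delta_{ab}v^j_a,\qquad\langle y^{j+1}_b,y^j_a\rangle=p^j_{ab}+O(2^{-j}).
\end{equation}
For $x\in\cF_j$, (C3) shows that $W_j\,\mathrm{diag}(x)W_j^*$ changes by $O(2^{-j})(1+\|x\|)$ when $j$ increases by one. These maps are contractive and asymptotically multiplicative, so they converge pointwise to a unital $*$-homomorphism $A\to\End_A(Y)$. We use it as a left action and identify $A$ with its image. Then
\begin{equation}\label{central}
xy^j_a=y^j_ax+O(2^{-j})(1+\|x\|)\qquad(x\in\cF_j).
\end{equation}
By (C1) the vectors $\lambda^{-1/2}\sum_ay^j_a$ converge at rate $O(2^{-j})$. Their limit $y_*$ is central, and $\langle y_*,y_*\rangle=1$.

Define
$$B=\{T\in\End_A(Y)\ :\ \lim_j\langle y^j_a,Ty^j_b\rangle=0\text{ for all }a\ne b\}.$$
The condition says that $W_j^*TW_j$ is asymptotically diagonal, so $B$ is a C*-algebra. It contains $A$ by \eqref{central}. The formula
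$$E(T)=\langle y_*,Ty_*\rangle=\lim_j\lambda^{-1}\sum_a\langle y^j_a,Ty^j_a\rangle$$
defines a conditional expectation onto $A$, and $\tau\circ E$ is a multiple of the canonical trace of $\End_A(Y)$. For $T\ge0$ in $B$ we have
$$\|T\|=\lim_j\max_a\|\langle y^j_a,Ty^j_a\rangle\|\le\lambda\|E(T)\|.$$
So $T\mapsto Ty_*$ identifies $B$, with inner product $E(S^*T)$, with a closed sub-bimodule of $Y$. It remains to show that $By_*=Y$. Then $B$ is a finitely generated projective Hilbert $A$-module, and any frame is a quasi-basis.

Fix $j$ and $a_0$. For $k\ge j$ define diagonal matrices $z^k=\mathrm{diag}(z^k_a)$ by
$$z^j_a=\delta_{aa_0}v^j_a,\qquad z^{k+1}_b=\sum_ap^k_{ab}z^k_ap^k_{ab}.$$
Thus $z^{k+1}$ is the diagonal part of $p^{k*}z^kp^k$, so the $z^k$ are bounded independently of $j$ and $k$. By (C4), $z^k_a\in\cF_{k+1}$.

We have $[z^k_a,p^k_{ab}]=O(2^{-k})$. For $k=j$ this follows from (C1). For $k>j$, the projection $p^k_{ab}$ almost commutes with $p^{k-1}_{ca}$ by (C2), and with $z^{k-1}_c$ by (C3). Since the entries in a row of $p^k$ are almost orthogonal, it follows that $S_k^*z^kS_k=z^{k+1}+O(2^{-k})$.

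Hence $W_kz^kW_k^*$ converges to some $T\in B$, and $Ty_*=\lambda^{-1/2}y^j_{a_0}+O(2^{-j})$. Every $y=\sum_ay^j_a\langle y^j_a,y\rangle$ is thus within $O(2^{-j})\|y\|$ of $By_*$. Now let $j\to\infty$.
\end{proof}

\subsection{Mixing chains}\label{sec:mix}

A \emph{magic unitary} is a square matrix $u$ of projections whose rows and columns sum to $1$. We write $u^{\otimes k}$ for the unitary matrix with entries $u_{b_1a_1}\cdots u_{b_ka_k}$. We use the following known result.

\begin{thm}[\cite{Ban,BB,BCF}]\label{magic}
Let $\Lambda$ be a finite set with $|\Lambda|\ge10$. There is a magic unitary $u\in M_\Lambda(M_d(\C))$ such that, for every $k$, the vectors in $(\C^\Lambda)^{\otimes k}$ fixed by $u^{\otimes k}$ and the operators on $(\C^\Lambda)^{\otimes k}$ commuting with $u^{\otimes k}$ are spanned by the tensors of the noncrossing partitions of $k$ and $2k$ points, respectively. These tensors are linearly independent over any index set with at least four elements.
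\end{thm}

Indeed, the Hopf algebra of $S^+_\Lambda$ has an inner faithful finite dimensional $*$-representation \cite[Section 4.2]{BCF}. Such a representation has the same intertwiners as the quantum group \cite{BB}, and these were computed in \cite{Ban}.

Suppose now that $\Sigma=C\sqcup\Lambda$ with $|\Lambda|\ge10$, and that $v^j_a=1$ for $a\in\Lambda$. Fix $u$ as above and a subset $\Lambda_0\subseteq\Lambda$ with four elements.

\begin{defn}\label{mixingdef}
\begin{enumerate}
\item Step $j$ of a chain is \emph{plain} if $p^j_{ab}=\delta_{ab}1$ whenever $a$ or $b$ is in $\Lambda$.
\item Step $j$ is \emph{twisted} if $p^j_{ab}=0$ when exactly one of $a,b$ is in $\Lambda$, and $p^j_{ab}=\zeta_j(u_{ba}\oplus\delta_{ab})$ for $a,b\in\Lambda$. Here $\zeta_j:M_d(\C)\oplus\C\to A$ is a unital $*$-homomorphism with $\tau(\zeta_j(1\oplus0))\in[\frac14,\frac34]$. We require these entries to commute up to $4^{-j}$ with the entries of $p^{j-1},p^j,p^{j+1}$ indexed by $C\times C$.
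\item Steps $j,j+1,j+2$ form a \emph{clearing triple} if $a_3\in\Lambda$ whenever $a_0\in C\cup\Lambda_0$ and $p^j_{a_0a_1},\ p^{j+1}_{a_1a_2},\ p^{j+2}_{a_2a_3}$ are all nonzero.
\end{enumerate}
Write $\mathsf P$, $\mathsf T$ and $\mathsf C$ for a plain step, a twisted step and a clearing triple. The chain is \emph{mixing} if for all $g,s\ge1$ it contains infinitely many occurrences of the word
\begin{equation}\label{word}
\mathsf P^g\,(\mathsf T\,\mathsf P^g)^s\;\mathsf C\,\mathsf P^g\;\mathsf T\,\mathsf P^g.
\end{equation}
\end{defn}

\begin{thm}\label{mixing}
The extension $A\subseteq B$ of a mixing $\lambda$-chain has index $\lambda$. Its weak closure $N\subseteq M$ is an irreducible subfactor with Temperley--Lieb--Jones standard invariant. The bimodule ${}_AB_A$ generates a strongly outer action of $\PSU(2)_q$ on $A$.
\end{thm}

\begin{proof}
Fix $m\ge1$, and let $H_m$ be the space of $A$-central vectors in $Y^{\boxtimes m}\boxtimes_AN$. The main task is to show that $\dim H_m$ is at most the Catalan number $c_m$.

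\smallskip
\emph{Step 1: coordinates.} For $\tp a\in\Sigma^m$ and $\xi\in H_m$ put
$$\xi^t_{\tp a}=\langle y^{t+1}_{a_1}\boxtimes\cdots\boxtimes y^{t+m}_{a_m},\ \xi\rangle\in N.$$
These are coordinates in a frame, so they are uniformly bounded and $\sum_{\tp a}\|\xi^t_{\tp a}\|_2^2=\|\xi\|_2^2$. The following hold up to $O(2^{-t})$:
\begin{align}
\xi^{t+1}_{\tp b}&=\sum_{\tp a}p^{t+1}_{a_1b_1}\cdots p^{t+m}_{a_mb_m}\,\xi^t_{\tp a},\label{evolve}\\
v^{t+r}_{a_r}\,\xi^t_{\tp a}&=\xi^t_{\tp a}\qquad(1\le r\le m),\label{support}\\
[x,\xi^t_{\tp a}]&=0\qquad(x\in\cF_{t+1},\ \|x\|\text{ bounded}).\label{commute}
\end{align}
For \eqref{evolve}, compute the inner product of two frame vectors one factor at a time using \eqref{frames}. The partial product $p^{t+1}_{a_1b_1}\cdots p^{t+r-1}_{a_{r-1}b_{r-1}}$ lies in $\cF_{t+r+1}$, so it passes through $y^{t+r+1}_{b_r}$ by \eqref{central}. For \eqref{support}, move $v^{t+r}_{a_r}$ through the last $m-r$ factors. For \eqref{commute}, move $x$ through all the factors and use that $\xi$ is central.

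Next, $\xi^t_{\tp a}$ is asymptotically close in $\|\cdot\|_2$ to a bounded sequence of elements of $\cF_{t+m+1}$. To see this, fix $t_0$. By Kaplansky's theorem we can approximate the $\xi^{t_0}_{\tp a}$ within $2^{-t_0}$ by elements of $\bigcup_j\cF_j$ whose norms are bounded independently of $t_0$. Evolve these by the right side of \eqref{evolve}. Since $\prod_j\max(1,\|p^j\|)<\infty$, the results stay bounded and stay within $O(2^{-t_0})$ of $\xi^t_{\tp a}$. By (C4) they lie in $\cF_{t+m+1}$ for large $t$. Now let $t_0$ tend slowly to infinity.

\smallskip
\emph{Step 2: the choice of word.} For $k\le m$ define a unital trace preserving completely positive map on $\End((\C^\Lambda)^{\otimes k})$ by
$$\Gamma(D)=(\id\otimes\mathrm{tr})\big(u^{\otimes k}(D\otimes1)(u^{\otimes k})^*\big).$$
Comparing Hilbert--Schmidt norms shows that its fixed points are the operators commuting with $u^{\otimes k}$. So the Ces\`aro means of $\Gamma$ converge to the trace preserving expectation $\Gamma_\infty$ onto this algebra.

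Let $e$ be the projection onto $(\C^{\Lambda_0})^{\otimes k}$, and let $f$ be the kernel projection of $\Gamma_\infty(e)$. Then $\Tr(fe)=0$, so $efe=0$. The linear independence in Theorem \ref{magic} gives $f=0$. Hence there is an $s$ such that
\begin{equation}\label{positive}
\Tr\Big(e\sum_{i=0}^s\Gamma^i(D)\Big)>0\quad\text{for all }k\le m\text{ and all nonzero }D\ge0.
\end{equation}
Take $g=2m+2$, and choose $t_n\to\infty$ such that the word \eqref{word} begins at step $t_n+1$.

\smallskip
\emph{Step 3: passing to the ultrapower.} In $N^\omega$ put
$$v^{[i]}=(v^{t_n+i})_n,\qquad p^{[i]}=(p^{t_n+i})_n,\qquad\xi^{[i]}=(\xi^{t_n+i})_n.$$
All the approximate relations become exact. Say that an element has \emph{level} $i$ if it is represented by a bounded sequence from the sets $\cF_{t_n+i}$. Then:
\begin{itemize}
\item The entries of $v^{[i]}$ have level $i+1$, and those of $p^{[i]}$ have level $i+2$. Both commute with all elements of level $i$.
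\item The $\xi^{[i]}_{\tp a}$ have level $i+m+1$ and commute with all elements of level $i+1$.
\end{itemize}
Averaging with the unitaries in (C4) gives
\begin{equation}\label{indep}
\tau(xy)=\tau(x)\tau(y)\quad\text{if $x$ has level $i$ and $y$ commutes with all elements of level $i+1$.}
\end{equation}

The evolution \eqref{evolve} from time $i$ to time $i+1$ consists of $m$ \emph{moves}. For $r=m,\dots,1$ in turn, we apply $p^{[i+r]}$ to the $r$-th index. On any family that satisfies the support conditions \eqref{support}, this move preserves the $N^\omega$-valued inner product in the $r$-th index, because $\sum_bp^{[i+r]}_{ab}p^{[i+r]}_{a'b}=\delta_{aa'}v^{[i+r]}_a$. It replaces the $r$-th support condition by the one for $v^{[i+r+1]}$. It preserves the other support conditions, since at that moment they involve $v^{[l]}$ with $l\le i+r-1$ or $l\ge i+r+2$.

Call $i$ a \emph{checkpoint} if steps $i+1,\dots,i+g$ form one of the blocks $\mathsf P^g$ of \eqref{word}. At a checkpoint, $\xi^{[i]}_{\tp a}=\xi^{[i+m+1]}_{\tp a}$ for $\tp a\in\Lambda^m$. This element has level $i+m+1$ and commutes with level $i+m+2$. By \eqref{indep} it is a scalar. So at every checkpoint the $\Lambda^m$-part of $\xi$ is a vector in $(\C^\Lambda)^{\otimes m}$. Let $\varphi(\xi)$ be this vector at the checkpoint following the clearing triple. It depends linearly on $\xi$.

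At the next checkpoint the $\Lambda^m$-part is $\zeta(u^{\otimes m}\varphi(\xi)\oplus\varphi(\xi))$, where $\zeta:M_d(\C)\oplus\C\to N^\omega$ is injective. Its entries are again scalars, so $\varphi(\xi)$ is fixed by $u^{\otimes m}$. Thus $\varphi$ has rank at most $c_m$.

\smallskip
\emph{Step 4: $\varphi$ is injective.} Let $\xi\ne0$. Choose $I\subseteq\{1,\dots,m\}$ such that $\xi^{[0]}$ has a nonzero coordinate in $\Lambda^I\times C^{I^c}$, and put $k=|I|$. Define positive matrices $D^i$, indexed by $\Lambda^I$, by
$$D^i_{\tp f\tp f'}=\sum_{\tp c\in C^{I^c}}\tau\big(\xi^{[i]}_{\tp f\tp c}\,\xi^{[i]*}_{\tp f'\tp c}\big).$$

Consider consecutive checkpoints $i$ and $i'=i+g+1$ separated by a twisted step. Between them, no move exchanges $C$ and $\Lambda$. The moves on the indices in $I$ multiply out to $U=\zeta(u^{\otimes k}\oplus1)$. The entries of $U$ commute with all the $v^{[l]}_a$ and with all the $C\times C$ entries that occur. For the three nearest steps this is part of Definition \ref{mixingdef}, and for the others it follows from the levels. So we may apply $U$ first. The remaining moves act on the indices outside $I$, and they do not change $D$.

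A product of two coordinates of $\xi^{[i]}$ or their adjoints has level $i+m+2$. The entries of $U$ commute with level $i'\ge i+m+3$. So \eqref{indep} gives
$$D^{i'}=(\id\otimes\tau)\big(U(D^i\otimes1)U^*\big)=(1-w)D^i+w\,\Gamma(D^i)$$
for some $w\in[\frac14,\frac34]$. After $s$ twisted steps, $D$ therefore dominates $4^{-s}\sum_{l=0}^s\Gamma^l(D^0)$.

By \eqref{positive}, at the checkpoint before the clearing triple the restriction $\eta$ of $\xi$ to $(C\cup\Lambda_0)^m$ is nonzero. It satisfies the support conditions, and its scalar inner product with $\xi$ is positive. The evolution to the next checkpoint preserves this inner product and carries $\eta$ to a family supported on $\Lambda^m$. Hence $\varphi(\xi)\ne0$.

\smallskip
\emph{Step 5: conclusion.} A quasi-basis for $A\subseteq B$ is also one for $N\subseteq M$, so $M\cong Y\boxtimes_AN$. The case $m=1$ gives $N'\cap M=\C$. The Watatani index is therefore the scalar
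$$[M:N]=\dim_N(Y\boxtimes_AN)=\lim_j\sum_a\tau(v^j_a)=\lambda.$$
In the Jones tower, $M_{m-1}\cong Y^{\boxtimes m}\boxtimes_AN$, so $\dim(N'\cap M_{m-1})\le c_m$. Since $\lambda>4$, the Jones projections already generate a subalgebra of dimension $c_m$ \cite{Jon}. So the standard invariant is Temperley--Lieb--Jones.

Finally, $\End_{A\text{-}A}(Y^{\boxtimes m})$ embeds in $\End_{N\text{-}N}(L^2M_{m-1})=N'\cap M_{2m-1}$. The Jones projections generating the latter act either by $E$ on one factor or by $\lambda^{-1}\mu^*\mu$ on two adjacent factors, where $\mu$ is the multiplication of $B$. These maps are defined over $A$, so the embedding is onto. As $A$ is a summand of $Y$, the same holds for morphisms between different powers of $Y$. Thus the category generated by $Y$ maps fully faithfully onto the even part of $N\subseteq M$, which is $\PSU(2)_q$.
\end{proof}

\subsection{Regrouping projections in matrix algebras}

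Boldface letters now denote finite tuples of projections in a unital C*-algebra. Juxtaposition is concatenation, $\tp P^c$ is the tuple of complements, and $1^c$ consists of $c$ copies of the unit.

Write $\tp P\sim\tp Q$ if there is a matrix of projections with row sums $\tp P$ and column sums $\tp Q$. This relation is symmetric and compatible with concatenation. It persists if we reorder a tuple, or replace orthogonal members of a tuple by their sum. It holds for any two tuples of mutually commuting projections with the same sum.

Write $\tp P\approx_c\tp Q$ if $\tp P\tp M\sim\tp Q\tp M$ for some $\tp M$ of length $c$. Appending $\tp M^c$ to both sides and merging then gives $\tp P1^c\sim\tp Q1^c$. Concatenation shows that
\begin{equation}\label{trans}
\tp P\approx_c\tp Q\approx_{c'}\tp R\quad\Longrightarrow\quad\tp P\approx_{c+c'+|\tp Q|}\tp R.
\end{equation}

\begin{lem}\label{pairs}
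If two pairs $\tp P,\tp Q$ of real projection matrices have the same sum, then $\tp P\approx_2\tp Q$.
\end{lem}

\begin{proof}
We find a pair $\tp M$ with $\tp P\sim\tp M\sim\tp Q$. The matrices $S=P_1+P_2-1$ and $D=P_1-P_2$ anticommute, and $S^2+D^2=1$. So we may work on a single eigenspace $S^2=s^2$, with $0\le s\le1$. If $s=1$ the two pairs coincide. If $s=0$, take $\tp M=(1,0)$.

If $0<s<1$, let $E_\pm$ be the $\pm s$ eigenspaces of $S$. There is a real orthogonal map $W:E_+\to E_-$ such that $P_1$ and $P_2$ project onto the two subspaces
$$\big\{\big(\sqrt{1+s}\,\xi,\ \pm\sqrt{1-s}\,W\xi\big):\xi\in E_+\big\}.$$
Call this pair $\tp P(W)$. Likewise $\tp Q=\tp P(W')$. If $\sigma$ is a symmetric involution of $E_+$, splitting $\xi$ along its eigenspaces shows that $\tp P(W)\sim\tp P(W\sigma)$. The real orthogonal matrix $W^{-1}W'$ is a product $\sigma\sigma'$ of two symmetric involutions. Take $\tp M=\tp P(W\sigma)$.
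\end{proof}

Let $\Omega$ be a finite set and $f:\Omega\to[0,1]$. A \emph{pair over $f$} is a pair of real projections on $\ell^2(\Omega)$ whose sum is the diagonal matrix $2f$. Its \emph{degree} is the integer $2\sum f$. If there is a pair over $f$, the proof above shows that $f$ takes the values $t$ and $1-t$ equally often for $0<t<1$.

Conversely, let $\iota$ be an involution of $\Omega$ such that $f\circ\iota=1-f$ at the points it moves and $f\in\{0,\frac12,1\}$ at the points it fixes. We define a pair $\tp P(f,\iota)$ over $f$ as follows. On an orbit $\{x,\iota x\}$ it consists of the projections onto $\sqrt{f(x)}\,e_x\pm\sqrt{f(\iota x)}\,e_{\iota x}$. At a fixed point it is $(0,0)$, $(1,0)$ or $(1,1)$. With $\iota$ and the values at fixed points held fixed, this pair is uniformly continuous in $f$.

For the rest of this section we consider a sequence of finite sets $\Omega$ with $n=|\Omega|\to\infty$, suppressing the index. We work in $\cQ=\prod B(\ell^2\Omega)/\bigoplus B(\ell^2\Omega)$. A sequence of maps from $\Omega$ to $[0,1]$ or $[0,1]^2$ is \emph{equidistributed} if its empirical distribution tends to Lebesgue measure.

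\begin{lem}\label{close}
Let $f,g$ be equidistributed with $\|f-g\|_\infty\to0$. If $\tp P$ and $\tp Q$ are pairs over $f$ and $g$ of the same degree, then $\tp P\approx_{14}\tp Q$ in $\cQ$.
\end{lem}

\begin{proof}
Write the degree as $n+e$. Then $e=\#\{f=1\}-\#\{f=0\}=o(n)$. Let
$$J=\{i-\tfrac{n-e+1}2\ :\ 1\le i\le n\}.$$
Let $\iota$ send $y$ to $-y$ when $-y\in J$, and fix the remaining $|e|$ points. These lie at one end of $J$.

Choose bijections $\beta,\beta':\Omega\to J$ that list $f$ and $g$ in increasing order. Both $f\beta^{-1}(y)$ and $g\beta'^{-1}(y)$ equal $\frac12+\frac yn+o(1)$, uniformly in $y$. The pairs $\tp P(f\beta^{-1},\iota)$ and $\tp P(g\beta'^{-1},\iota)$ are defined, and they give the same pair $\tp C$ in the quotient algebra. By Lemma \ref{pairs},
$$\tp P\approx_2\beta^{-1}\tp C\beta,\qquad\tp Q\approx_2\beta'^{-1}\tp C\beta'.$$
The permutation $\pi=\beta'\beta^{-1}$ moves each point by at most some positive integer $D=o(n)$.

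Consider the cut points $\pm(iD+\frac14)$ for $i\ge1$. At each cut with $i$ odd, equally many points cross under $\pi$ in the two directions, and all of them lie within $D$ of the cut. Let $\pi_1$ exchange them in pairs. Then $\pi_1$ preserves the intervals between even cuts, and $\pi_2=\pi\pi_1$ preserves the intervals between odd cuts.

Each of these two partitions is cut out by a set symmetric about $0$, and has mesh $o(n)$. So for $i=1,2$ there is a function $h_i=f\beta^{-1}+o(1)$ which is constant on the intervals preserved by $\pi_i$, satisfies $h_i(-y)=1-h_i(y)$, and agrees with $f\beta^{-1}$ at the fixed points of $\iota$. The pair $\tp P(h_i,\iota)$ represents $\tp C$, and its conjugate by $\pi_i$ is also a pair over $h_i$. Lemma \ref{pairs} gives $\tp C\approx_2\pi_i^{-1}\tp C\pi_i$, and so
$$\tp C\approx_2\pi_1^{-1}\tp C\pi_1\approx_2\pi^{-1}\tp C\pi.$$
We have joined $\tp P$ to $\tp Q$ by four relations $\approx_2$ through three intermediate pairs. Now apply \eqref{trans}.
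\end{proof}

\begin{lem}\label{triples}
Let $f_1,f_2,f_3:\Omega\to[0,1]$ and $s:\Omega\to\{1,2\}$. Suppose that $(f_1,f_2)$ is equidistributed and that $\|f_1+f_2+f_3-s\|_\infty\to0$. Let $d_i=n+o(n)$ be integers with $d_1+d_2+d_3=2\sum s$.

Then there are pairs $\tp T_i$ of degree $d_i$, over functions $g_i$ with $\|g_i-f_i\|_\infty\to0$, such that $\tp T_1\tp T_2\tp T_3\sim\tp D$. Here $\tp D$ consists of four diagonal projections with sum $2s$.
\end{lem}

\begin{proof}
Let $\Delta_r=\{x\in[0,1]^3:x_1+x_2+x_3=r\}$. The distribution of $f=(f_1,f_2,f_3)$ tends to normalized area on the two triangles $\Delta_1\cup\Delta_2$. In particular $n_r:=\#s^{-1}(r)=n/2+o(n)$. We build a model from two kinds of blocks, each of which satisfies the conclusion exactly.

A \emph{singleton} is one point, on which $g=(g_1,g_2,g_3)$ takes a value in $\Delta_1\cup\Delta_2$ with coordinates in $\frac12\Z$. Here all the projections are $0$ or $1$.

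A \emph{quadruple} depends on $x\in\Delta_1$. It has two points with $g=x$ and two with $g=(1,1,1)-x$, corresponding to the summands of $\R^2\oplus\R^2$. Choose an orthonormal basis $(\sqrt{x_i},\eta_i)_{i=1}^3$ of $\R\oplus\R^2$, and let $R$ be the rotation by $\pi/2$. Let $T_i^\pm$ project onto the span of the orthonormal vectors
$$(\sqrt{x_i}\,e_1,\ \pm\eta_i),\qquad(\sqrt{x_i}\,e_2,\ \pm R\eta_i).$$
Then $T_i^++T_i^-=2x_i\oplus2(1-x_i)$. For a fixed sign and a fixed $l\in\{1,2\}$, the three vectors involving $e_l$ form an orthonormal basis of $\R e_l\oplus\R^2$. This regroups the six projections into four diagonal ones. A quadruple contributes $4$ to each degree.

Choose $\ell=o(n)$ of larger order than $1$, $|n_1-n_2|$ and all the $|d_i-n|$. Take $h=\lfloor(n_1-\ell)/2\rfloor$ quadruples whose parameters become uniformly distributed in $\Delta_1$. It remains to place $n_r-2h=\ell(1+o(1))$ singletons in each $\Delta_r$, contributing $d_i-4h=2\ell(1+o(1))$ to the $i$-th degree.

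Distribute the singletons in $\Delta_2$ as evenly as possible among its vertices. They contribute $\frac43\ell(1+o(1))$ to each degree. What is left is a nonnegative integer vector with coordinate sum $2(n_1-2h)$. It is a sum of $n_1-2h$ nonnegative integer vectors with coordinate sum $2$, and their halves give the singletons in $\Delta_1$.

Finally we match $s^{-1}(r)$ with the $n_r$ model points in $\Delta_r$. On $s^{-1}(r)$ the map $f$ is within $o(1)$ of $\Delta_r$, so we may assume that it takes values there. Cut $\Delta_r$ into finitely many triangles of diameter less than $\epsilon$. Any nonempty proper union of these has strictly smaller area than the union of the triangles touching it. So for large $n$, Hall's marriage theorem gives a bijection under which $f$ and $g$ differ by less than $2\epsilon$. Let $\epsilon$ tend slowly to $0$, and transport the model to $\Omega$.
\end{proof}

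For integers $k,r$ with $2k<r<3k$, we now define six projections on $\C^k$ with sum $r/k$. Put $\theta=\frac r{2k}-1$, and define functions on $\{1,\dots,k\}$ by
$$b(i)=\frac{i-1/2}k,\qquad I=1_{\{b+\theta>1\}},\qquad a=b+\theta-I.$$
If $r$ is even, $a$ is a rearrangement of $b$. If $r$ is odd, $a$ takes each value $\frac1k,\dots,\frac kk$ once. In either case there are pairs $\tp A$ and $\tp B$ over $a$ and $b$. The tuple
$$\tp X(k,r):=\tp A\,\tp B^c\,(I,I)$$
has sum $2a+2(1-b)+2I=r/k$.

\begin{prop}\label{transport}
For $\alpha\in(2,3)$ and $\epsilon>0$ there is $\eta>0$ with the following property. On a finite direct sum $\bigoplus_i\C^{k_i}\otimes\C^{k_i'}$, let
$$\tp P=\bigoplus_i\tp X(k_i,r_i)\otimes1,\qquad\tp Q=\bigoplus_i1\otimes\tp X(k'_i,r'_i).$$
Suppose that all $k_i,k_i'$ exceed $1/\eta$, that all $r_i/k_i$ and $r_i'/k_i'$ are within $\eta$ of $\alpha$, and that $\tp P$ and $\tp Q$ have the same total rank. Then there is a $100\times100$ matrix of projections whose row sums are within $\epsilon$ of $\tp Q1^{94}$ and whose column sums are within $\epsilon$ of $\tp P1^{94}$.
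\end{prop}

\begin{proof}
Take a sequence of such data with $\eta\to0$. Projections in $\cQ$ lift to sequences of projections, so it suffices to prove that $\tp P\approx_{94}\tp Q$ in $\cQ$.

Let $\Omega$ be the product basis. Write $\tp P=\tp A\tp B^c(I,I)$ and $\tp Q=\tp A'\tp B'^c(I',I')$, with functions $a,b,I,a',b',I'$ on $\Omega$. Both $(a,b')$ and $(a',b)$ are equidistributed, and uniformly on $\Omega$ we have
$$a+b'+I=a'+b+I'+o(1).$$
Put
$$s=\lceil a+b'\rceil\in\{1,2\},\qquad c=s-a-b',\qquad s'=s+I-I'.$$
Then $a'+b+c=s'+o(1)$.

We adjust these at the points where $s'\notin\{1,2\}$. If $s'=0$, then $s=1$ and $c=o(1)$, and we redefine $(c,s,s')=(1,2,1)$. If $s'=3$, then $s=2$ and $c=1-o(1)$, and we redefine $(c,s,s')=(0,1,2)$. Now $(a,b',c;s)$ and $(a',b,c;s')$ both satisfy the hypotheses of Lemma \ref{triples}, and we still have $s+I=s'+I'$.

The equality of total ranks says precisely that
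$$2\textstyle\sum s-\deg\tp A-\deg\tp B'=2\sum s'-\deg\tp A'-\deg\tp B.$$
This common value is $n+o(n)$, and we use it as $d_3$ in both applications of Lemma \ref{triples}. For $(d_1,d_2)$ we use the degrees of $\tp A,\tp B'$ in the first and of $\tp A',\tp B$ in the second. We obtain $\tp T_i,\tp D$ and $\tp T_i',\tp D'$. By Lemma \ref{close},
$$\tp A\approx_{14}\tp T_1,\quad\tp B'\approx_{14}\tp T_2,\quad\tp T_3'\approx_{14}\tp T_3,\quad\tp T_1'\approx_{14}\tp A',\quad\tp T_2'\approx_{14}\tp B.$$
We also have
$$\tp T_1\tp T_2\tp T_3\sim\tp D,\quad\tp D(I,I)\sim\tp D'(I',I'),\quad\tp D'\sim\tp T_1'\tp T_2'\tp T_3',\quad\tp B\tp B^c\sim\tp B'\tp B'^c.$$
The last relation holds because $(e,1-e)\sim(f,1-f)$ for commuting projections $e,f$.

Concatenating all nine relations gives $\tp P\tp M\sim\tp Q\tp M$. The tuple $\tp M$ consists of the six pairs $\tp T_i,\tp T'_i$, the tuples $\tp B,\tp B',\tp D,\tp D'$, and five auxiliary tuples of length $14$. Its length is $12+12+70=94$.
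\end{proof}

\section{Actions on noncommutative tori}

From now on $A$ is as in Theorem \ref{main}. Every simple noncommutative torus $A_\Theta$ satisfies these hypotheses \cite{Phi}. Since $K_0(A_\Theta)$ is free abelian,
$$\RM(A_\Theta)=\{\lambda\ :\ \lambda\,\tau_*K_0(A_\Theta)\subseteq\tau_*K_0(A_\Theta)\}.$$

\subsection{No-go results}

The necessary condition is a standard K-theoretic argument, of the kind used in \cite{EJ}. It needs no largeness assumption on $\lambda$.

\begin{prop}\label{nogo}
If $\lambda\notin\RM(A)$, then $A$ has no tracial extension of index $\lambda$ and no strongly outer action of $\PSU(2)_q$.
\end{prop}

\begin{proof}
Let $X\in\mathrm{Bim}(A)$. The canonical trace of $\End_A(X)$ restricts on the left copy of $A$ to a multiple of $\tau$. So tensoring with $X$ is an endomorphism of $K_0(A)$ that scales $\tau_*$ by the right dimension $\dim X=\tau_*[X]$. Hence $\dim X\in\RM(A)$.

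For a tracial extension with quasi-basis $(m_i)$, we have
$$\dim B=\sum_i\tau E(m_i^*m_i)=\sum_i\tau E(m_im_i^*)=\lambda.$$
For a strongly outer action, let $X$ be the image of the self-dual simple object of dimension $\lambda-1$. The associated $N$-bimodule is irreducible, so the product of its left and right dimensions is $(\lambda-1)^2$. By self-duality these dimensions are equal. Thus $\lambda-1\in\RM(A)$.
\end{proof}

\subsection{Approximately central subalgebras}

We use Dadarlat's classification of morphisms \cite{Dad}. Let $A_1,A_2$ be simple, separable, unital C*-algebras of tracial rank zero, with $A_1$ nuclear and satisfying the UCT. Suppose that a class in $KK(A_1,A_2)$ induces a unital order preserving map on $K_0$. Then its action on total K-theory $\underline K$ is induced by a unital $*$-homomorphism, which is unique up to approximate unitary equivalence.

Fix $\alpha\in\RM(A)\cap(2,3)$. By the UCT there is $\kappa\in KK(A,A)$ that scales $\tau_*$ by $\alpha$. Order the polynomial ring $\Z[x]$ by declaring a nonzero $h$ to be positive when $h(\alpha)>0$. Since $\Z[\alpha]$ is dense in $\R$, this is a simple dimension group with a unique state. Let $\cD$ be the simple unital AF algebra with $K_0(\cD)=\Z[x]$ and $[1]=1$ \cite{EHS}. It has a unique trace.

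A \emph{weight} on a finite dimensional C*-algebra $D$ is the map $\nu:K_0(D)\to\Z[x]$ induced by a unital embedding into $\cD$. Equivalently, it is a unital homomorphism that is strictly positive on nonzero projections. Multiplying polynomials turns weights on $D$ and $D'$ into a weight $\nu\nu'$ on $D\otimes D'$.

A unital $*$-homomorphism $\Phi:A\otimes D\to A$ has \emph{type} $\nu$ if, for each minimal projection $e\in D$, the map $\Phi(\,\cdot\otimes e)$ acts on $\underline K(A)$ as the polynomial $\nu[e]$ evaluated at $\kappa$.

\begin{lem}\label{types}
\begin{enumerate}
\item Homomorphisms of each type exist, and they are unique up to approximate unitary equivalence.
\item One can choose $\Phi$ of a given type so that $\Phi(y\otimes1)$ is arbitrarily close to $y$ for all $y$ in a given finite set.
\item If $\Phi,\Phi'$ have types $\nu,\nu'$, then $\Phi'\circ(\Phi\otimes\id)$ has type $\nu\nu'$.
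\end{enumerate}
\end{lem}

\begin{proof}
The class $\nu[e](\kappa)$ scales $\tau_*$ by $\nu[e](\alpha)>0$. The order on $K_0(A)$ is the strict order given by $\tau_*$, so this class is order preserving. Since $A$ has cancellation, there is a unital embedding $D\to A$ under which each $e$ has class $\nu[e](\kappa)[1]$. It is unique up to unitary conjugacy. Now apply Dadarlat's theorem to maps $A\to eAe$, with one $e$ for each summand of $D$. This proves (1).

The map $\Phi(\,\cdot\otimes1)$ acts trivially on $\underline K(A)$, so it is approximately inner. This gives (2). Part (3) is immediate.
\end{proof}

\subsection{Actions of $\PSU(2)_q$}

\begin{proof}[Proof of Theorem \ref{main}]
Clearly (3) implies (2), and each of (2) and (4) implies (1) by Proposition \ref{nogo}. By Theorem \ref{mixing}, it remains to construct a mixing $\lambda$-chain for each $\lambda\in\RM(A)$ with $\lambda\ge508$. Fix in advance which steps will be plain, twisted and clearing, by concatenating the words \eqref{word} so that each occurs infinitely often.

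\smallskip
\emph{Integer $\lambda$.} Take $C=\varnothing$, $|\Lambda|=\lambda$, and all $v^j_a=1$. Three plain steps then form a clearing triple. The algebra $A$ is approximately divisible \cite{BKR,EGL,Lin}. So it has unital finite dimensional subalgebras that commute arbitrarily well with a given finite set and have all summands of size at least $4d$. These provide the maps $\zeta_j$ for the twisted steps. Choosing $\cF_j$ and $\zeta_j$ alternately gives a mixing chain.

\smallskip
\emph{Non-integer $\lambda$: the finite dimensional data.} Put $\alpha=2+\lceil\lambda\rceil-\lambda\in\RM(A)\cap(2,3)$. Let
$$C=\{1,\dots,6\}\sqcup\{l_1,\dots,l_{100}\}\sqcup\{r_1,\dots,r_{100}\},\qquad|\Lambda|=\lceil\lambda\rceil-204\ge304.$$
Choose distinct labels $f^e_i\in\Lambda\setminus\Lambda_0$ for $1\le e\le3$ and $1\le i\le100$. Give $Z=M_d(\C)\oplus\C$ a weight for which $\nu[1\oplus0](\alpha)\in[\frac14,\frac34]$.

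Choose a decreasing sequence $\eta_j<4^{-j}$ such that $\eta_j$ works in Proposition \ref{transport} for $\epsilon=4^{-j-1}$. Since $\cD$ is simple and infinite dimensional with a unique trace, it has a unital subalgebra $D_j=\bigoplus_sM_{k_s}(\C)$ with the following properties:
\begin{itemize}
\item the class $x\in K_0(\cD)$ is the image of a rank vector $(\rho_s)\in K_0(D_j)$;
\item $k_s>1/\eta_j$, and $\rho_s/k_s$ lies in $(2,3)$ within $\eta_j$ of $\alpha$.
\end{itemize}
Let $\tp X^j=\bigoplus_s\tp X(k_s,\rho_s)$, a tuple of six projections in $D_j$.

Embed $D_j\otimes D_{j+1}$ into $\cD$ with the product weight. The total classes of $\tp X^j\otimes1$ and $1\otimes\tp X^{j+1}$ in $K_0(\cD)$ are $x\cdot1$ and $1\cdot x$. They therefore already agree in some finite dimensional subalgebra $T_j$ with $D_j\otimes D_{j+1}\subseteq T_j\subseteq\cD$. Apply Proposition \ref{transport} in each summand of $T_j$. We get a $100\times100$ matrix $G^j$ of projections in $T_j$ whose row sums are within $4^{-j-1}$ of $(1\otimes\tp X^{j+1})1^{94}$, and whose column sums are within $4^{-j-1}$ of $(\tp X^j\otimes1)1^{94}$.

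\smallskip
\emph{Placing the data in $A$.} We make choices in the order
$$\dots,\ \cF_j,\ \Phi_j,\ \Psi_{j-1},\ \cF_{j+1},\ \Phi_{j+1},\ \Psi_j,\ \dots$$
Every approximation below can be made arbitrarily good, and we make those with index $j$ much better than $4^{-j-1}$.

Using Lemma \ref{types}, choose $\Phi_j:A\otimes(Z\otimes D_j)\to A$ of the product type, with $\Phi_j(y\otimes1)$ close to $y$ for $y\in\cF_j$. Put $\phi_j=\Phi_j(1\otimes\cdot\,)$.

Choose $\Psi_j:A\otimes(Z\otimes T_j\otimes Z)\to A$ of the product type. Its restriction to $A\otimes(Z\otimes D_j)\otimes(Z\otimes D_{j+1})$ has the same type as $\Phi_{j+1}\circ(\Phi_j\otimes\id)$. After conjugating $\Psi_j$, we may assume that these two maps nearly agree on $\cF_j\otimes1$ and on the unit ball of the finite dimensional factor. Put $\psi_j=\Psi_j(1\otimes\cdot\,)$.

The set $\cF_{j+1}$ is chosen to satisfy (C4), to contain the $j$-th term of a fixed dense sequence, and to contain the images under $\phi_j$ of a system of matrix units. This is possible because $v^j$ and $p^{j-1}$, defined below, use only $\phi_{j-1}$, $\phi_j$ and $\psi_{j-1}$.

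With these choices, the ranges of $\phi_j$ and $\psi_j$ nearly commute with $\cF_j$. Moreover, $\psi_j$ nearly restricts to $\phi_j$ on $Z\otimes D_j$ and to $\phi_{j+1}$ on $Z\otimes D_{j+1}$.

\smallskip
\emph{The chain.} Put $v^j_a=1-\phi_j(X^j_a)$ for $a\in\{1,\dots,6\}$, and $v^j_a=1$ for all other labels. Their sum is within $\eta_j$ of $6-\alpha+200+|\Lambda|=\lambda$. At every step put
$$p^j_{a,l_a}=v^j_a,\qquad p^j_{r_a,a}=v^{j+1}_a\quad(1\le a\le6),\qquad p^j_{r_i,l_k}=\psi_j(G^j_{ik}).$$
This gives the correct sums in the rows $a$ and $r_i$ and in the columns $a$ and $l_k$. The remaining rows $\{l_i\}\sqcup\Lambda$ and columns $\{r_i\}\sqcup\Lambda$ are filled as follows, with all unnamed entries equal to $0$.
\begin{itemize}
\item At a plain step, $p^j_{l_i,r_i}=1$, and $p^j_{aa}=1$ for $a\in\Lambda$.
\item At a twisted step, $p^j_{l_i,r_i}=1$, and the $\Lambda\times\Lambda$ block is defined by $\zeta_j=\phi_j|_Z$.
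\item At the $e$-th step of a clearing triple, $p^j_{l_i,f^e_i}=p^j_{f^e_i,r_i}=1$, and $p^j_{aa}=1$ for the other $a\in\Lambda$.
\end{itemize}

Conditions (C1), (C3) and (C4) hold by construction. For (C2) we look at the middle label $b$.
\begin{itemize}
\item If $b\in\{1,\dots,6\}$, both entries lie in $\{0,v^{j+1}_b\}$.
\item If $b=l_i$, the entry $p^{j+1}_{bc}$ is a scalar.
\item If $b=r_i$, the entry $p^j_{ab}$ is a scalar.
\item If $b\in\Lambda$, one of the two entries is a scalar, since twisted steps are never adjacent.
\end{itemize}

The range of $\zeta_j$ commutes with $v^j$. It nearly commutes with $v^{j-1}$, which lies in $\cF_j$. It nearly commutes with $\psi_{j-1}(T_{j-1})$ and $\psi_j(T_j)$, because $Z$ is a separate tensor factor of the domains of these maps. It nearly commutes with $v^{j+1}$ and $p^{j+1}$, because it is spanned by elements of $\cF_{j+1}$. So the twisted steps satisfy Definition \ref{mixingdef}.

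Finally, consider three steps that were designated as clearing. At the $e$-th of them, each $r_i$ is sent into $\{1,\dots,6\}\cup\{l_k\}$, each $a\le6$ is sent to $l_a$, and each $l_i$ is sent to $f^e_i$. The label $f^e_i$ is fixed by the other two steps, and $\Lambda_0$ is fixed by all three. So every path that starts in $C\cup\Lambda_0$ ends in $\Lambda$. The chain is mixing.
\end{proof}

\subsection{Index values of noncommutative tori}\label{sec:cons}

\begin{cor}
Let $\theta$ be irrational and $\lambda\ge508$. The conditions of Theorem \ref{main} hold for $A_\theta$ if and only if $\lambda(\Z+\theta\Z)\subseteq\Z+\theta\Z$. In particular, $A_\theta$ has a tracial extension of non-integer index if and only if $\theta$ is quadratic.
\end{cor}

\begin{proof}
The range of the trace is $\Z+\theta\Z$. Its multiplier ring is an order in $\mathbb Q(\theta)$ if $\theta$ is quadratic, and is $\Z$ otherwise. Apply Theorem \ref{main} and Proposition \ref{nogo}.
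\end{proof}

\begin{cor}
Let $\lambda=(q+q^{-1})^2\ge508$. Then $\PSU(2)_q$ has a strongly outer action on some simple noncommutative torus if and only if $\lambda$ is an algebraic integer.
\end{cor}

\begin{proof}
A number that preserves a nonzero finitely generated subgroup of $\R$ is an algebraic integer. Conversely, if $\lambda\in\Z$, then any simple torus will do. If $\lambda$ is an algebraic integer of degree $k\ge2$, take the tensor product of $k-1$ copies of the rotation algebra with parameter $\lambda$. This is a simple noncommutative torus. By the K\"unneth theorem, the range of its trace is $\Z+\lambda\Z+\dots+\lambda^{k-1}\Z=\Z[\lambda]$.
\end{proof}

\begin{cor}
If $\lambda$ has a Galois conjugate of modulus greater than $\lambda$, then no strongly outer action of $\PSU(2)_q$ on $A$ is an AT-action in the sense of \cite{EJ}. For example, for $\lambda=1000-100\sqrt2$ the algebra $A_{\sqrt2}$ carries strongly outer actions of $\PSU(2)_q$, and none of them is an AT-action.
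\end{cor}

\begin{proof}
Suppose that such an action is an inductive limit of actions on circle algebras $A_n$. The object of dimension $\lambda$ acts on $K_0(A_1)=\Z^k$ by a nonnegative integer matrix. By the proof of Proposition \ref{nogo}, the restriction of $\tau_*$ is a strictly positive eigenvector of its transpose, with eigenvalue $\lambda$. So $\lambda$ is the spectral radius. But every Galois conjugate of $\lambda$ is also an eigenvalue, a contradiction. Existence in the example follows from $\RM(A_{\sqrt2})=\Z[\sqrt2]$.
\end{proof}

\end{document}
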